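\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

\subjclass[2020]{14E05, 14D06}
\title{Specialization and jumps of irrationality in surface families}
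\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Esser proved that the degree of irrationality does not go up in a family of klt surfaces when a Galois cover computes it on the generic fiber. We remove the Galois hypothesis in degree $3$, and we show by smooth examples that it cannot be removed in any degree $d\geq5$. We also allow rational singularities and bound the possible increase in every degree.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior under specialization of the \textit{degree of irrationality}
\[ \irr(X)=\min\{\deg f \mid f\colon X\dashrightarrow\P^{\dim X}\text{ dominant}\}. \]
For curves this is the gonality, which can only drop on a special fiber. The corresponding problem in higher dimensions appears in \cite[Section 4]{BDELU17} and \cite[Question 1.1]{CE24}:

\begin{question}\label{ques}
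Suppose that the very general member of a smooth proper family of complex varieties has degree of irrationality at most $d$. Does every member?
\end{question}

\noindent The answer is yes for $d=1$, by Kontsevich and Tschinkel \cite{KT19}. Chen and Stapleton \cite{CS20} showed that maps of degree at most $d$ to ruled varieties specialize, and deduced a positive answer for regular surfaces. Chen and Esser \cite{CE24} treated families of klt surfaces whose very general member is birationally a Galois cover of $\P^2$ of degree $d$. This includes the case $d=2$. They suggested that a jump from $3$ to $4$ might occur at a product of elliptic curves. That candidate was ruled out by Lee \cite{Lee26} and by Huang, Jiang and Yang \cite{HJY26}. The latter authors proved that an abelian surface has degree of irrationality $3$ exactly when it has a polarization of type $(1,1)$, $(1,2)$, $(1,3)$ or $(1,6)$.

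Our first result strengthens the theorem of Chen and Esser:

\begin{theorem}\label{thm:main}
Let $\pi\colon\Xc\to B$ be a flat proper family of integral surfaces with rational singularities over a smooth connected complex curve. Suppose that the very general fiber has a dominant rational map to $\P^2$ of degree $d$.
\begin{enumerate}
\item If $d\leq3$, or if the map is Galois, then $\irr(\Xc_b)\leq d$ for all $b\in B$.
\item In every case, $\irr(\Xc_b)\leq\lfloor(d+1)^2/4\rfloor$ for all $b\in B$.
\end{enumerate}
\end{theorem}

\noindent Thus a jump from $3$ to $4$ never occurs for surfaces. For the Galois case and for (2), we only need that $\Xc_b$ is normal and has a resolution whose exceptional curves are rational. This allows every log canonical singularity except the simple elliptic ones, where cones over plane cubics give counterexamples.

Our second result shows that Question~\ref{ques} nevertheless has a negative answer in dimension two:

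\begin{theorem}\label{thm:jump}
For every $d\geq5$ there is a smooth projective family of surfaces $\Xc\to B$ over a pointed curve $(B,0)$ such that
\[ \irr(\Xc_b)\leq d\ \text{ for all } b\neq0,\qquad \irr(\Xc_0)=2\lfloor d/2\rfloor+2>d. \]
For every $\epsilon>0$ there is also such a family with $\irr(\Xc_0)>(2-\epsilon)\irr(\Xc_b)$ for all $b\neq0$, with no condition imposed on $d$ or on the value of $\irr(\Xc_0)$.
\end{theorem}

\noindent Together these theorems answer Question~\ref{ques} for surfaces for all $d\neq4$. We do not settle $d=4$, where Theorem~\ref{thm:main} gives only $\irr(\Xc_0)\leq6$. Nor do we know whether the bound in (2) can be made linear.

We start from the idea of \cite{CS20} that the special fiber covers a surface ruled over some curve $C$. The fibers of the generic map specialize to a linear series on $C$, and this gives (2) and the Galois case. In degree $3$ we compare the limits of differential forms on different sheets of the cover, and find that a counterexample would have to be an abelian surface. The examples come from degenerating $\P^2\times C$ to an unstable $\P^2$-bundle over $C$.

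\subsection*{Conventions and Preliminaries}
We work over $\C$. Projective bundles parametrize quotients. Holomorphic forms on a singular surface are those on a resolution. The trace of a holomorphic $1$-form or $2$-form under a generically finite map to a rational surface is zero. In particular, a general fiber of such a map has the \textit{Cayley--Bacharach property}: a canonical divisor through all but one of its points contains the last one (see \cite{BDELU17}).

We often use \textit{Zariski's lemma} \cite[Lemma 2.45]{KM98}: a prime divisor over a variety, whose center is not contained in the singular locus, appears after blowing up its successive centers finitely many times.

\section{Ruled limits and linear series}\label{sec:ruled}

Let $\pi$ be as in Theorem~\ref{thm:main}. Fix $0\in B$ and put $X=\Xc_0$. As in \cite[Section 3]{CE24}, after a finite base change and shrinking $B$ we may assume that $\pi$ has a section and that there is a $B$-map $\Xc\dashrightarrow\P^2\times B$ of degree $d$, Galois if the given map is. Let $t$ be a local parameter at $0$.

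The valuation $\ord_X$ restricts to a divisorial valuation on $\P^2\times B$. By flattening and resolution, we can choose a smooth blow-up $\Yc\to\P^2\times B$ on which it is a divisor $E$, and such that the normalization $\Xc'$ of $\Yc$ in $\C(\Xc)$ maps to $\Xc$:
\[ \Xc\xleftarrow{\ \mu\ }\Xc'\xrightarrow{\ f\ }\Yc. \]
We also write $X$ for its strict transform in $\Xc'$. Since $\ord_X(t)=1$, both $X$ and $E$ have multiplicity one in their fibers. By Zariski's lemma, $E$ is birational to $C\times\P^1$ for a smooth projective curve $C$. Let $e\leq d$ be the degree of $X$ over $E$. For $y\in\Yc_0$, let $Z(y)$ be the zero-cycle $\mu_*f^{-1}(y)$ of degree $d$ on $X$, with points counted with their local degrees.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Let $W$ be a component of $\Xc'_0$ such that $\mu(W)$ is a curve. Then $W$ is birational to $D\times\P^1$ for a curve $D$ through which $\mu|_W$ factors.
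\item A dominant rational map $h$ from $X$ to a smooth projective curve of positive genus is a morphism, and the divisors $h_*Z(y)$, $y\in\Yc_0$, are linearly equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
As $X$ is normal, $\Xc$ is smooth at the generic point of $\mu(W)$. So (1) follows from Zariski's lemma. In (2), $h$ is a morphism on a resolution and contracts the exceptional curves, which are rational. Finally, $\Yc_0$ is rationally chain connected, so its map to the Picard variety of the curve is constant.
\end{proof}

\begin{proposition}\label{prop:series}
If $C$ is rational, or $X$ is ruled, or $f$ is Galois, then $\irr(X)\leq d$. If $C$ is irrational, then it carries a $g^e_d$, and $\irr(X)\leq e(d-e+1)$.
\end{proposition}

\begin{proof}
If $C$ is rational, then $\irr(X)\leq e$. If $X$ is ruled over an irrational curve $C'$, then Lemma~\ref{lem:basic}(2) gives a moving linear series of degree $d$ on $C'$. Hence $\irr(X)\leq\gon(C')\leq d$.

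Suppose that $C$ is irrational, and let $h\colon X\to C$ be the induced map. If $y\in E$ lies over a general point $c\in C$, then $h_*Z(y)\geq e[c]$. In characteristic zero, the members of a linear series of dimension $r$ have multiplicity at most $r$ at a general point. So $C$ has a $g^e_d$. Therefore $\gon(C)\leq d-e+1$ and $\irr(X)\leq e(d-e+1)$.

The class of $e[c]$ varies with $c$, so $h_*Z(y)-e[c]$ is not constant on $E$. Thus some component $W\neq X$ of $f^{-1}(E)$ dominates a curve in $X$. It is ruled by Lemma~\ref{lem:basic}(1). If $f$ is Galois, then $X$ is birational to $W$, and the ruled case applies.
\end{proof}

\section{Triple covers and differential forms}\label{sec:three}

This section is devoted to the following statement.

\begin{theorem}\label{thm:three}
In the setting of Section~\ref{sec:ruled}, if $d=3$ then $\irr(X)\leq3$.
\end{theorem}

We assume throughout that $\irr(X)>3$. By Proposition~\ref{prop:series}, $X$ is not ruled, $e=2$, and $C$ is elliptic. The general fiber $F$ of $h\colon X\to C$ is a double cover of $\P^1$. It is connected and of positive genus, since $X$ is not ruled. Let $\iota$ be the birational involution of $X$ over $E$.

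\subsection*{A ruled triple cover}
Apply Zariski's lemma to $E$ over $\P^2\times B$. Since $\ord_E(t)=1$, the special fiber is smooth at the generic point of each center. Stop at the first model $\Wc$ on which the center is an irrational curve $C_1$. The component $Y$ of $\Wc_0$ containing $C_1$ is rational, and $C$ dominates $C_1$. We may assume that $\Yc$ dominates $\Wc$, and we also regard $Y$ as a component of $\Yc_0$. Let $T$ be the fiber of $\Yc\to\Wc$ over a general point $c\in C_1$. It is a connected curve.

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item Every component of $f^{-1}(T)$ not lying in $X$ is contracted by $\mu$, and $C\to C_1$ is birational.
\item The divisor $P=f^*Y$ is integral. It is birational to $D\times\P^1$ for an elliptic curve $D$ through which $\mu|_P$ factors.
\end{enumerate}
\end{lemma}

\begin{proof}
A component of $f^{-1}(T)$ lies in a general fiber of $W\to C_1$ for some component $W$ of $\Xc'_0$. If $\mu(W)$ is a curve, this fiber consists of rulings as in Lemma~\ref{lem:basic}(1), because $C_1$ is irrational. This proves the first claim. It follows that $h_*Z$ is constant on $T$. Its value has degree $3$ and contains $2[c']$ for each $c'\in C$ over $c$, so there is only one such $c'$.

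Thus $h_*Z$ maps $Y$ to the plane $g^2_3$ of $C$ and is birational on $C_1$. Since $Y$ is rational, this map must be dominant. So for general $y\in Y$ the three points of $h_*Z(y)$ are distinct and all move. Hence $P$ is reduced and each of its components dominates $C$. No component can then be birational to $Y$, so $P$ is irreducible. Take $D$ from Lemma~\ref{lem:basic}(1). The map $Y\dashrightarrow\Sym^3D$ has two-dimensional image contained in a linear series, so $D$ is elliptic.
\end{proof}

We identify $C_1$ with $C$ and take $F=h^{-1}(c)$. Let $T^+$ be the part of $f^{-1}(T)$ on which $h\mu=c$. It is open and closed in $f^{-1}(T)$ and has degree $2$ over $T$. It is connected, because each connected component surjects onto $T$ and so meets $F$. By Lemma~\ref{lem:P}(1), the set $T_x=T^+\cap\mu^{-1}(x)$ is therefore connected for each $x\in F$. A neighborhood $U$ of $T^+$ is a double cover of a neighborhood of $T$. Its covering involution extends $\iota$ and sends $T_x$ to $T_{\iota x}$.

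Choose origins so that the $g^2_3$ on $D$ is $|3[0]|$ and the map $\varphi\colon D\to C$ induced by $h\mu$ is an isogeny. Put
\[ J=\{(p_1,p_2,p_3)\in D^3 \mid p_1+p_2+p_3=0\}. \]
The quotient $J\to J/S_3=|3[0]|=\P^2$ is branched along the dual curve $S$ of the cubic $D$, a sextic whose singularities are nine ordinary cusps. Let $\rho\colon\bar Y\to\P^2$ be the normalization of this plane in $\C(Y)$. Let $Q$ be the normalization of $\bar Y\times_{\P^2}J$, with finite projections $q\colon Q\to\bar Y$ and $a\colon Q\to J$. Then $P$ is birational to $Q/(23)$, with ruling $p_1$. The surface $Q$ is irreducible, since otherwise $P$ would dominate $J$.

View $C$ as a curve in $\bar Y$, on which $\rho$ is birational. Let $C_{ij}$ be the union of the components of $q^{-1}(C)$ on which $\varphi(p_i)=\varphi(p_j)$. On a component of $C_{12}$, the difference $p_1-p_2$ is a constant $\tau$ and $p_1$ takes every value. Hence $\varphi^{-1}(c)=\{p_1,p_2\}$, that is, $\ker\varphi=\{0,\tau\}$. If $\tau=0$, then $\rho(C)=S$. If $\tau\neq0$, then $\rho(C)$ has degree $3$ and $C_{12}$ is irreducible.

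The curve $D_0=\mu(P)\subset X$ meets $F$ in the images $x_1,x_2$ of $p_1,p_2$. These points may coincide, and $x_2=\iota x_1$.

\begin{lemma}\label{lem:unram}
If $\tau\neq0$, then $a$ is \'etale. If $\tau=0$, then $\rho$ is unramified at the generic point of $C$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a general fiber of $p_1$ on $Q$. It is a double cover of the rational curve $R=q(\Gamma)$, which is the pullback of a line by $\rho$. Let $\Phi_{ij}\subset Q$ be the curve fixed by $(ij)$, and let $\ell$ be its degree over $\{p_i=p_j\}\subset J$. Then $\Phi_{23}\cdot\Gamma=4\ell$ and $\Phi_{12}\cdot\Gamma=\Phi_{13}\cdot\Gamma=\ell$. The Hurwitz formulas for $\Gamma\to\P^1$ and for $q$ give
\[ K_Q\cdot\Gamma=4\ell-4,\qquad K_{\bar Y}\cdot R=-\ell-2. \]
Since $\bar Y$ is rational and $C$ has geometric genus one, the adjunction sequence on a resolution shows that $K_{\bar Y}+C$ is effective. Thus $\ell+2\leq\deg\rho(C)$.

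We represent $K_Q$ by the ramification divisor of $a$. An effective $S_3$-invariant divisor of degree zero on $\Gamma$ is zero, because the sum of the three conjugates of $\Gamma$ is ample. If $\tau\neq0$, then $\ell\leq1$. So $K_Q=0$, and $a$ is \'etale by purity.

Now let $\tau=0$, so that $\ell\leq4$, and let $n$ be the ramification index of $\rho$ along $C$. If $n$ is even, the normalization of $P$ is unramified over the general point of $C$. The ruling over $p_1=p_2$ then has two distinct points mapping to the connected set $T_{x_1}$. This gives a loop in $\mu^{-1}(x_1)$. That fiber is a tree, since $x_1$ is a general point of $D_0$ and $\Xc$ is smooth there. Hence $n$ is odd.

It follows that $q^*C=2\sum C_{ij}$ and that $a$ has index $n$ along each $C_{ij}$. As $\sum C_{ij}\cdot\Gamma=6$, we get $6(n-1)\leq4\ell-4\leq12$. It remains to exclude $n=3$. In that case all these inequalities are equalities:
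\[ \ell=4,\qquad K_Q=q^*C,\qquad K_{\bar Y}+C\sim0. \]
So $\rho$ is branched only over $S$, and $\rho^*S=3C+2C'+\Delta$, where $C+C'+\Delta$ is reduced and $C+\Delta$ is the branch divisor of $q$. Descending $(dp_1\wedge dp_2)^{\otimes2}$ to $\bar Y$ gives $2K_{\bar Y}\sim C-\Delta$. Hence $\Delta\sim3C$.

On the minimal resolution of $\bar Y$, write $K+\hat C+N\sim0$ with $\hat C$ the strict transform of $C$ and $N$ exceptional. By the negativity lemma, $N$ is effective and contains every exceptional curve over a point of $C$. Adjunction gives $2p_a(\hat C)-2+N\cdot\hat C=0$. Thus $C$ is smooth and lies in the smooth locus of $\bar Y$.

We claim that $C\cap\Delta=\emptyset$. A common point would lie over a cusp $x^3=y^2$ of $S$. The $\C^*$-action on the cusp lifts to the local cover after a finite reparametrization. So there are local coordinates $z,u$ on $\bar Y$, of weights $1$ and $w>0$, in which $x,y$ are homogeneous of weights $2,3$, with $C=\{u=0\}$ and $(x,y)|_C=(z^2,z^3)$. Let $v_1,v_2$ be homogeneous equations of $\Delta,C'$. Up to constants,
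\[ x^3-y^2=u^3v_2^2v_1,\qquad \frac{\partial(x,y)}{\partial(z,u)}=u^2v_2. \]
So $v_2$ and $v_1$ have weights $4-3w\geq0$ and $3w-2>0$. These are integers, as neither is divisible by $u$. Hence $w=4/3$ or $w=1$. If $w=4/3$, then $x$ and $y$ do not involve $u$, and $\rho$ is not finite. If $w=1$, we complete the square and use $u^3\mid x^3-y^2$ to get
\[ x=z^2+ru^2,\qquad y=z^3+\tfrac32rzu^2+su^3,\qquad v_2=2sz-r^2u, \]
with $s\neq0$. At the point $(z,u)=(r^2,2s)$ of $\{v_2=0\}$,
\[ x=r(r^3+4s^2),\quad y=(r^3+2s^2)(r^3+4s^2),\quad x^3-y^2=-4s^4(r^3+4s^2)^2. \]
The last quantity must vanish. So $\rho$ contracts the line $\{v_2=0\}$, again contradicting finiteness. This proves the claim.

Now $3C$ and $\Delta$ span a base point free pencil. As $K_Q=q^*C$, it induces an elliptic fibration on $Q$ for which the $C_{ij}$ are vertical. The general fibers map to translates of one elliptic curve in $J$, and hence so do all vertical curves. But $a(C_{12})$ and $a(C_{13})$ are not parallel. This excludes $n=3$.
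\end{proof}

\subsection*{Limits of one-forms}
As in \cite[Section 2]{CE24}, there is an abelian scheme $\Ac\to B$ and a morphism $\Xc\to\Ac$ which is the Albanese map on every fiber. The holomorphic $1$-forms on $X$ form a space $\C\alpha_0\oplus H^-$, where $\alpha_0=h^*dc$ and $\iota$ acts by $-1$ on $H^-$. A closed rational $1$-form vanishing on the fibers of $h$ comes from $C$. So a nonzero closed anti-invariant form has nonzero restriction to $F$.

Extend $\alpha_0$ to a holomorphic family $\alpha=(\alpha_t)$ of $1$-forms on the $\Ac_t$, and pull it back to $U$. Along $X$ we expand the relative form
\[ \alpha-\iota^*\alpha=t^k\vartheta+O(t^{k+1}),\qquad k\geq1,\quad\vartheta\neq0. \]
The left side is nonzero because it restricts to $d\varphi(p_1)-d\varphi(p_2)$ on $P$. The involution of $U$ agrees with that of the completed local ring of $\Xc'$ along $X$ over that of $\Yc$ along $E$. Hence $\vartheta$ is a rational $1$-form on $X$, independent of $c$. It is closed and anti-invariant.

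Since $\iota$ acts by $-1$ on $H_1(F)$, a class $\gamma\in H_1(F)$, viewed also in $H_1(\Ac_t)$, satisfies
\begin{equation}\label{eq:period}
2\int_\gamma\alpha_t=t^k\int_\gamma\vartheta+O(t^{k+1}).
\end{equation}

\begin{lemma}\label{lem:poles}
The local primitives of $\vartheta|_F$ are meromorphic, with at most simple poles at $x_1,x_2$ and no other poles. The form $\vartheta|_F$ is not exact.
\end{lemma}

\begin{proof}
Take a small smooth surface in $\Wc$ transverse to $C$ at $c$, and consider its preimage in $U$. This is a family of curves over the $t$-disc. Its central fiber consists of $T^+$ and some branches in $P$. If $\tau\neq0$ there are two branches, attached to $T_{x_1}$ and $T_{x_2}$. If $\tau=0$ there is one, attached to $T_{x_1}=T_{x_2}$. By Lemma~\ref{lem:unram}, $\varphi(p_1)-\varphi(p_2)$ is a local parameter on each branch.

Fix $x\in F$. Since $\mu$ contracts $T_x$ and $T_{\iota x}$, we have $\alpha-\iota^*\alpha=dv$ for a holomorphic function $v$ near $T_x$ on this family. After subtracting a function of $t$, we have $v=t^kv_k+\cdots$ along $F$, with $dv_k=\vartheta|_F$. Then $v$ vanishes on $T_x$ and has a simple zero on each branch attached there. Take small circles around $x$ in $F$ and around the origins of these branches. Moved into a nearby fiber, they bound a compact region on which $v$ is holomorphic. The argument principle gives
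\[ \ord_x(v_k)+\#\{\text{branches attached to }T_x\}\geq0. \]
This proves the first claim, except that it may allow a double pole when $x_1=x_2$. In that case $x_1$ is fixed by $\iota$, and anti-invariance makes the order of the pole odd.

If $\vartheta|_F$ were exact, it would have a nonzero anti-invariant primitive in $H^0(F,\O(x_1+x_2))$. As $g(F)\geq1$, every function in this space is invariant.
\end{proof}

\begin{lemma}\label{lem:G}
There is a morphism $\psi\colon X\to G$ to an elliptic curve such that $(h,\psi)\colon X\to C\times G$ has degree $2$. Moreover $x_1\neq x_2$, the map $\psi|_F$ is unramified at these points, $\psi$ contracts $D_0$, $g(F)\leq2$, and $H^-=\psi^*H^0(G,\Omega^1_G)$.
\end{lemma}

\begin{proof}
Choose cycles $\gamma_i$ on $F$ whose periods form a basis of the dual of $H^-$. Correcting $\alpha$ by extensions of forms in $H^-$, we arrange that $\int_{\gamma_i}\alpha_t=0$ for all $t$. By \eqref{eq:period}, $\int_{\gamma_i}\vartheta=0$.

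By Lemma~\ref{lem:poles}, $\vartheta$ has no residues along horizontal curves. So it defines a monodromy invariant class in $H^1(F,\C)$, and this class is nonzero. By the global invariant cycle theorem \cite[Section 4.3]{Voi03}, it comes from $H^-\oplus\overline{H^-}$. Thus $H^-\neq0$. If $\vartheta|_F$ were holomorphic, it would come from $H^-$ and would vanish by the choice of the $\gamma_i$. So $\vartheta$ has a double pole along $D_0$.

Let $0\neq\beta\in H^-$. Since $\iota$ acts on $D_0$ through translation by $\tau$ on $D$, the pullback of $\beta$ to $D$ is zero. Near a general point of $D_0=\{y=0\}$ we can therefore write $\vartheta=d(r/y)$ and $\beta=d(sy)$ with $r,s$ holomorphic. It follows that $\vartheta\wedge\beta$ has at most a simple pole along $D_0$. The invariant form $(\vartheta\wedge\beta)/dc$ on $F$ then descends to a $1$-form on $\P^1$ with at most one simple pole. Hence $\vartheta\wedge\beta=0$.

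The ratio $\vartheta/\beta$ is a nonconstant invariant rational function. Let $\psi\colon X\dashrightarrow G$ be its Stein factorization. Being closed, $\vartheta$ and all the forms in $H^-$ are pulled back from $G$. In particular $g(G)\geq1$ and $\psi$ is a morphism. Comparing poles, we see that $\psi(D_0)$ is a point $o$ and that $(\psi|_F)^*[o]$ is the reduced divisor supported on $\{x_1,x_2\}$. So $(h,\psi)$ has degree $\#\{x_1,x_2\}$.

Suppose that $g(G)\geq2$. Take independent classes in $H^1(G,\mathbb R)$ with zero product. They extend to $\Ac$ over a small disc, over which $\Xc$ retracts to $X$. So they give independent real classes with zero product on a resolution of a general $\Xc_t$. Their $(1,0)$-parts are independent and have zero wedge product. By the Castelnuovo--de Franchis theorem, $\Xc_t$ maps onto a curve $G'$ of genus at least $2$.

The images $g_1,g_2,g_3\in G'$ of a general fiber of $\Xc_t\dashrightarrow\P^2$ are distinct, as $3$ is prime and $G'$ is irrational. They move in a $g^1_3$, with local parameter $s$. Like $X$, the surface $\Xc_t$ has maximal Albanese dimension. So it has a holomorphic $1$-form $\eta$ that is nonzero on the fibers over $G'$. Let $\eta_i$ be its three local branches on $\P^2$. Taking traces gives
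\[ \sum_i\eta_i\wedge ds=0,\qquad \sum_i\frac{g_i^*\beta'}{ds}\,\eta_i\wedge ds=0\quad\text{for all }\beta'\in H^0(G',\Omega^1_{G'}). \]
By Riemann--Roch, the vectors $(g_i^*\beta'/ds)_i$ span the plane of vectors with sum zero. Hence all $\eta_i\wedge ds$ vanish, contrary to the choice of $\eta$.

So $G$ is elliptic. If $x_1=x_2$, then $X$ is birational to $C\times G$, and $\irr(X)=3$ by \cite{Lee26,HJY26}. Therefore $x_1\neq x_2$. The involution $\iota$ acts on $(G,o)$ by $-1$, and $F\to G$ is the normalized pullback of the double cover $F/\iota\to G/\iota$. This cover of $\P^1$ by $\P^1$ is branched at the image of $o$ and at one other point. Thus $F\to G$ has at most two branch points, and $g(F)\leq2$.
\end{proof}

\subsection*{Leading terms on the ruled cover}
We now know that $\tau\neq0$, that $D\to D_0$ is birational, and that $Q$ is an abelian surface. Let $D_P\subset P$ be the section of the ruling which is the image of $C_{12}$ and of $C_{13}$. The \textit{leading term} on $P$ of a function or relative form $\xi$ is the restriction of $t^{-\ord_P\xi}\xi$ to $P$. If $\xi$ has trace zero under $f$, then its leading term has trace zero under $P\to Y$.

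\begin{lemma}\label{lem:leading}
Let $\xi$ be a function, respectively a relative $2$-form, which is regular at the generic point of $D_0$ in $\Xc$. Suppose that $\xi|_X$ is nonzero and vanishes to order $m$ along $D_0$. Then the only possible horizontal pole of its leading term is $D_P$, with order at most $m$, respectively $m+2$.
\end{lemma}

\begin{proof}
Apply Zariski's lemma to $P$ over $\Xc$. Each center is birational to $D_0$ and lies generically in the smooth locus of the special fiber. So for a suitable lift $y$ of an equation of $D_0\subset X$ and some $j\geq1$, the divisor $P$ is obtained by blowing up $(y,t^j)$. The function $z=y/t^j$ is a coordinate on the rulings. In this blow-up $T_{x_1}$ is contracted to a point of both $D_P$ and $X$, so $D_P=\{z=\infty\}$.

The expansion of a function $\xi$ as above contains the monomial $y^m$. Its leading term is therefore a polynomial in $z$ over $\C(D)$ of degree at most $m$. For forms, use the generator $dx\wedge dy=t^jdx\wedge dz$, where $x$ is nonconstant on $D_0$.
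\end{proof}

\begin{lemma}\label{lem:trace}
Consider nonzero rational functions and $2$-forms on $P$ with trace zero and no horizontal poles other than $D_P$. Such a function has a pole of order at least $2$ along $D_P$. Any two such forms with poles of order at most $3$ are proportional.
\end{lemma}

\begin{proof}
Pull back to $Q$, dividing by $dp_1\wedge dp_2$ in the case of forms. We obtain a function $\xi_1$ with $(23)^*\xi_1=\varepsilon\xi_1$, where $\varepsilon=1$ for functions and $\varepsilon=-1$ for forms. Its cyclic conjugates satisfy $\xi_1+\xi_2+\xi_3=0$. This relation excludes poles along fibers of $p_1$, and it shows that $\xi_1$ is not constant. So the polar divisor of $\xi_1$ is $m(C_{12}+C_{13})$ with $m\geq1$.

Near $C_{12}$, put $v=p_1-p_2-\tau$ and write $\xi_1=rv^{-m}+\cdots$. Then $\xi_2=-rv^{-m}+\cdots$. The function $r$ on $C_{12}$ is thus regular away from $C_{13}$, and also away from $C_{23}$. The three curves have no common point, since $\tau\neq0$. So $r$ is a nonzero constant.

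If $m=1$, the restriction of $\xi_1dv$ to a general translate of $C_{13}$ has poles, all with residue $r$. This violates the residue theorem, so $m\geq2$. Next, $(12)^*\xi_1=\varepsilon\xi_2$ and $(12)^*v=-v$ give $(-1)^m=-\varepsilon$. A form with $m\leq3$ therefore has $m=2$, and it is determined by $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:G}, $\Ac$ has relative dimension $2$ and $X\to\Ac_0$ has degree $1$ or $2$. In the first case $\Ac_0\to C\times G$ has degree $2$, so $\Ac_0$ has a polarization of type $(1,2)$. Then $\irr(X)=3$ by \cite[Theorem 1.1]{HJY26}, which in this case builds on \cite{TY95}. So $\Xc\to\Ac$ has degree $2$.

Let $\omega$ be a nonzero holomorphic $2$-form on the generic fiber, scaled by a power of $t$ so that $\omega|_X$ is regular and nonzero. Since $g(F)\leq2$ and $x_1\neq x_2$, it vanishes to order at most $1$ along $D_0$. By Lemmas~\ref{lem:leading} and \ref{lem:trace}, the leading terms of all such forms are proportional. Given a second form $\omega'$, repeated subtraction expands $\omega'/\omega$ along $P$ as a Laurent series in $t$ with constant coefficients. Thus $\omega'/\omega$ is constant on the fibers of $\pi$. The general fiber therefore has $p_g\leq1$ and $q=2$, so it is not of general type.

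By Kawamata's theorem \cite[Theorem 13]{Kaw81}, a finite cover of an abelian surface which is not of general type is branched only along translates of one elliptic curve. The map $X\to\Ac_0$ has a nonempty branch curve, since an Albanese map cannot factor through a nontrivial \'etale cover. By purity, this curve lies in the limit of the branch curves of $\Xc_t\to\Ac_t$. Hence there is a quotient $\Ac\to\mathcal G$ onto a family of elliptic curves which contracts it to a finite set. The branch curve is $\iota$-invariant, so the $1$-form of $\mathcal G_0$ pulls back to an eigenvector of $\iota$.

Suppose that this eigenvector is $\alpha_0$. Choose the extension $\alpha$ to come from $\mathcal G$. Then all periods of $\vartheta|_F$ vanish by \eqref{eq:period}, contradicting Lemma~\ref{lem:poles}.

Otherwise the eigenvector spans $H^-$, so $\Xc\to\mathcal G$ contracts $D_0$. A relative $1$-form of $\mathcal G$ then has a holomorphic primitive $u$ near $D_0$. The trace of $u$ is a function of $t$, and we normalize $u$ so that it is zero. By Lemma~\ref{lem:G}, $u|_X$ vanishes to order exactly $1$ along $D_0$. By GAGA, $u$ is algebraic on every infinitesimal neighborhood of $D_0$, so Lemma~\ref{lem:leading} applies to it. Its leading term has trace zero and at most a simple pole along $D_P$. This contradicts Lemma~\ref{lem:trace}.
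\end{proof}

\section{Unstable bundles and plane curve fibrations}\label{sec:examples}

We now construct the examples, with new notation. Let $C\subset\P^2$ be a smooth curve of degree $c\geq3$ and genus $g$, so that $\gon(C)=c-1$. Put $L=\O_C(1)$ and $M=\ker(\O_C^3\to L)$. Every line bundle quotient of $M^\vee$ is globally generated and nontrivial, and so has degree at least $c-1$. Thus $M$ is stable, and $\Sym^kM$ is semistable of slope $-kc/2$.

Let $\Vc\subset\O^3_{C\times\mathbb A^1}$ be generated by $M$ and $t\O^3$. This is a vector bundle with $\Vc_0=M\oplus L$ and $\Vc_t=\O_C^3$ for $t\neq0$. It is the usual degeneration of an extension to a split one; see \cite{Bea17} for a study of limits of trivial bundles. Let $h\colon T=\P(\Vc_0)\to C$ have tautological class $H$ and fiber class $F$. Let $z$ be the equation of $T_\infty=\P(M)\in|H-h^*L|$.

Fix $n\geq3$ and a line bundle $A$ on $C$ of degree $d\geq nc/2$. Let
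\[ \Lambda\subset H^0(T,nH+h^*A)=\bigoplus_{j=0}^nH^0(\Sym^{n-j}M\otimes L^j\otimes A)\,z^j \]
be the space of sections that extend to $\P(\Vc)$. It contains $H^0(\Sym^{n-j}M\otimes A)\cdot H^0(L)^jz^j$ for each $j$. If $d>nc/2+2g-2$, it is the whole space, because the corresponding $H^1$ vanishes.

\begin{lemma}\label{lem:family}
A smooth surface $X\in|\Lambda|$ is the special fiber of a smooth projective family whose other fibers have degree of irrationality at most $d$. Moreover $\irr(X)\leq n(c-1)$.
\end{lemma}

\begin{proof}
Extend the equation of $X$ and shrink $\mathbb A^1$. The other fibers lie in $|\O(n)\boxtimes A|$ on $\P^2\times C$. They are connected and have degree $d$ over $\P^2$. The projection from $X$ to the ruled surface $T_\infty$ has degree at most $n$; if it is not dominant, then $X$ is itself ruled over a cover of $C$ of degree at most $n$. Either way the last bound follows.
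\end{proof}

For lower bounds we use the Cayley--Bacharach method of \cite{BDELU17}; see \cite{LZ26} for its use on elliptic surfaces. Let $f\colon X\dashrightarrow\P^2$ be dominant, with general fiber $Z$. Then $Z$ meets $r$ fibers of $h$ in $m$ points each, where $m$ is the degree of $(f,h)$ onto its image. The reduced divisors $h(Z)$ move in a linear series, so
\[ \deg f=mr,\qquad r\geq c-1. \]
By adjunction, $K_X=(n-3)H+h^*(K_C+A)$.

\begin{proposition}\label{prop:CB}
Suppose that $3c(n-2)\geq2n(c-1)$ and that $X\in|\Lambda|$ is smooth. Then $\irr(X)\geq(n-1)(c-1)$. If $X\to C$ has no section, then $\irr(X)=n(c-1)$.
\end{proposition}

\begin{proof}
The hypothesis implies $n\geq4$. Suppose that $mr<n(c-1)$. Then $m\leq n-1$. Put $k=\min(m-1,n-3)$, so that $m(n-2-k)\geq n-2$. All slopes of $\Sym^k\Vc_0\otimes L^{n-3-k}\otimes A(-h(Z))$ are at least
\[ \frac{3c}2(n-2-k)-r\ \geq\ \frac{n(c-1)}m-r\ >\ 0. \]
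So its twist by $K_C$ has no $H^1$. Thus any form of degree $k$ on one of the $r$ planes meeting $Z$, multiplied by $z^{n-3-k}$, extends to a canonical form vanishing on the other $r-1$ fibers. Since $Z$ avoids $T_\infty$, the $m$ points in this plane have the Cayley--Bacharach property for curves of degree $k$.

Curves of degree $m-1$ separate any $m$ points, and curves of degree $m-2$ do so unless the points are collinear. Hence $m=n-1$ and the points are collinear. This gives the first bound.

A general fiber $X_p$ of $X\to C$ therefore has a map $X_p\to X_p'$ of degree $n-1$ with collinear fibers. The residual point of each line defines a map $X_p'\to X_p$, which is constant because $g(X_p)\geq2$. These points form a section of $X\to C$.
\end{proof}

For the rest of this section, $c=3$. Then $T_\infty$ is the elliptic ruled surface $\Sym^2C$, on which $H^2=-3$. We recall that an effective class $aH+bF$ on it has $2b\geq3a\geq0$. It has a one-parameter family of sections of class $H+2F$, and an elliptic pencil of class $4H+6F$ with three double fibers.

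\begin{proposition}\label{prop:six}
Let $n\geq4$ and $d\in\{2n-2,2n-1\}$. For a suitable $A$, a very general $X\in|\Lambda|$ is smooth and has $\irr(X)=2n$.
\end{proposition}

\begin{proof}
On $T_\infty$, take the union of a general member of the elliptic pencil, $n-4$ distinct sections of class $H+2F$, and $d-2n+2$ fibers. Choose $A$ so that this reduced curve lies in $|nH+h^*A|$. The bundles $A$ and $\Sym^{n-1}M\otimes A$ are globally generated. So $|\Lambda|$ has no base points off $T_\infty$, and the coefficient of $z$ can be chosen nonzero at the finitely many singular points of $X\cap T_\infty$. Hence a general $X$ is smooth.

By Proposition~\ref{prop:CB}, it remains to show that a very general $X$ has no section. The members having a section form a countable union of closed subsets of $|\Lambda|$, by properness of Chow varieties. So one member without a section suffices, however singular.

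Choose an isogeny $\varphi\colon D\to C$ of degree $n$, a line bundle $N$ on $D$ with norm $A$, and a nonzero section $u$ of $\varphi^*M\otimes N$. If $d>3n/2$, these exist by Riemann--Roch. In the remaining case $(n,d)=(4,6)$, take $D$ to be the curve chosen above and $N^{-1}=\ker(\varphi^*M\to H|_D)$.

The bundle $\varphi_*N$ is semistable, with slope strictly between $1$ and $2$. So the map $u\colon M^\vee\to\varphi_*N$ is injective, and $\varphi_*N$ is globally generated. Choose $s\in H^0(N)$ such that $(u,s)\colon M^\vee\oplus\O\to\varphi_*N$ is injective, and choose $0\neq\lambda\in H^0(\O_C^3)$. The norm of $u+ts\lambda$ is a section of $\Sym^n\Vc\otimes A$. The generic fiber over $C$ of the corresponding member of $|\Lambda|$ consists of $n$ conjugate lines with no common point. It therefore has no $\C(C)$-point.
\end{proof}

For $d=5$ the fibers are cubics, and the Cayley--Bacharach property alone is not enough.

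\begin{lemma}\label{lem:NL}
Let $(n,d)=(3,5)$. A very general $X\in|\Lambda|$ is smooth, and $\Pic X=\Z H\oplus h^*\Pic C$.
\end{lemma}

\begin{proof}
Here $|\Lambda|$ is complete and ample, and it cuts out a pencil on $T_\infty$. The class $3H+5F$ splits there only as $(H+2F)+(2H+3F)$. So every member of the pencil is reduced, and only finitely many are reducible. Its self-intersection is $3<4$, so the general member is smooth, also at the base points.

The sections divisible by $z$ form the very ample system $|2H+h^*(A+L)|$. It follows that the surfaces singular at a point of $T_\infty$ have codimension at least $2$ in $|\Lambda|$, that $|\Lambda|$ embeds $T\setminus T_\infty$, and that two general members meet in a smooth curve. Thus the discriminant has at most one divisorial component, and a general pencil is a Lefschetz pencil whose vanishing cycles are conjugate.

The monodromy proof of the Noether--Lefschetz theorem \cite[Sections 3.2--3.3]{Voi03} now applies. Since $p_g(X)=5$ and $h^{2,0}(T)=0$, every algebraic class on $X$ is orthogonal to the vanishing cycles, and so comes rationally from $T$. The Lefschetz hyperplane theorem gives the integral statement.
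\end{proof}

\begin{proposition}\label{prop:five}
The surface $X$ of Lemma~\ref{lem:NL} has $\irr(X)=6$.
\end{proposition}

\begin{proof}
Suppose that $\deg f=mr\leq5$, so $m\leq2$. If $m=2$, the generic fiber of $X\to C$ has an involution. By Tsen's theorem, it then has a line bundle of degree $2$ or one of order $2$. Both are excluded by Lemma~\ref{lem:NL}. So $m=1$. Since $K_X=h^*A$, the Cayley--Bacharach property forces $r=5$ and $h(Z)\in|A|$.

Blow up to obtain morphisms $f\colon X'\to Y$ and $\rho\colon Y\to|A|$, where $X'$ is smooth, $Y$ is smooth and rational, and $\rho(y)=h_*f^{-1}(y)$. Put $R=\rho^*\O(1)$. Then $X'$ maps birationally onto a divisor $\bar X=\{s=0\}\in|R\boxtimes A|$ on $Y\times C$, and $f_*F\equiv R$. Write
\[ N=K_{X'/X}=\sum e_i,\qquad f^*R\equiv bH+jF-\sum m_ie_i, \]
where the $e_i$ are the total exceptional curves and $m_i\geq0$. We claim that
\begin{equation}\label{eq:mult}
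\sum m_i=N\cdot f^*R\leq(K_Y+R)\cdot R.
\end{equation}

The equation of $N\sim K_{X'}-h^*A$ pushes forward to a section $\sigma$ of $\omega_{\bar X}\otimes A^{-1}$, which is the pullback of $K_Y+R$. Let $c_1,\dots,c_5$ be the points over a general $y\in Y$. The vanishing of traces says that
\[ \sum_i\sigma(c_i)\Res_{c_i}(a\,dc/s)=0\qquad\text{for all }a\in H^0(A). \]
The residue theorem gives the only linear relation among these five residues. So $\sigma$ descends to $Y$ and defines a divisor $\Sigma\in|K_Y+R|$. Away from the curves contracted by $f$, the divisor $f^*\Sigma-N$ is the conductor of $\bar X$.

Let $\Gamma$ be a component of $N$ with $\Gamma\cdot f^*R>0$. Then $f(\Gamma)\subset\Sigma$. As $y$ varies in $f(\Gamma)$, the divisor $\rho(y)$ contains the fixed point $p=h(\Gamma)$, and at least two of its points move. The moving points correspond to curves dominating $C$. These curves are not in $N$, so they lie in the conductor, and the moving points are multiple. Hence $\rho(y)=p+2p'+2p''$. So $\Gamma$ is the only component of $N$ dominating $f(\Gamma)$, it maps birationally, and its multiplicity in $N$ equals that of $f(\Gamma)$ in $\Sigma$. This proves \eqref{eq:mult}.

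By Lemma~\ref{lem:NL}, $R\cdot R'=F\cdot f^*R'$ is divisible by $3$ for every $R'\in\Pic Y$. By unimodularity $R$ is divisible by $3$, so $R^2=9l$ for an integer $l\geq0$. On $X$ we have $H^2=5$ and $H\cdot F=3$, which gives $b=3l$. The class $bH+jF$ is nef, and intersecting it with $X\cap T_\infty\equiv H-3F$ gives $3j\geq4b$. Also $K_Y\cdot R=f^*K_Y\cdot F\leq K_{X'}\cdot F=0$. Using \eqref{eq:mult}, we obtain
\[ 117l^2\leq5b^2+6bj=5R^2+\sum m_i^2\leq45l+(9l+K_Y\cdot R)^2\leq45l+81l^2. \]
Hence $l\leq1$. If $l=1$, then $9+K_Y\cdot R$ is even and so at most $8$. This gives $117\leq109$, which is absurd.

Thus $l=0$, and $\rho$ factors through a fibration $Y\to\P^1$. Then $X$ is birational to the pullback of this fibration by a map $C\to\P^1$ of degree $5$, and $R$ is the class of a fiber, which has genus one. A rational genus one fibration has at most one multiple fiber, say of multiplicity $\nu\geq1$, and it has a $\nu$-section. So $3\mid\nu$. Some point of $C$ over this fiber has ramification index prime to $3$. Therefore $X\to C$ has a multiple fiber. By the canonical bundle formula, this contradicts $K_X=h^*A$.
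\end{proof}

\section{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Section~\ref{sec:ruled} at the point $b$. Both $d$ and $e(d-e+1)$ are at most $\lfloor(d+1)^2/4\rfloor$, so Proposition~\ref{prop:series} gives (2), as well as the Galois case of (1). For $d\leq2$ the bound in (2) equals $d$. The case $d=3$ is Theorem~\ref{thm:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
For the first statement, take $c=3$ and $n=\lfloor d/2\rfloor+1$. Combine Lemma~\ref{lem:family} with Proposition~\ref{prop:five} if $d=5$, and with Proposition~\ref{prop:six} if $d\geq6$.

For the second, take $n\geq6$ and $d=\lceil nc/2\rceil+2g$. Then $|\Lambda|$ is complete and base point free, so its general member is smooth. By Lemma~\ref{lem:family} and Proposition~\ref{prop:CB},
\[ \frac{\irr(\Xc_0)}{\irr(\Xc_b)}\geq\frac{(n-1)(c-1)}{\lceil nc/2\rceil+2g}\qquad(b\neq0). \]
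The right side tends to $2(c-1)/c$ as $n\to\infty$, and $c$ is arbitrary.
\end{proof}

\begin{corollary}
Let $d\neq4$. The condition $\irr\leq d$ specializes in all smooth projective families of complex surfaces if and only if $d\leq3$.
\end{corollary}

\begin{example}
The family with $(n,d)=(4,6)$ consists of minimal surfaces of general type. Indeed, the slopes of $\Vc_t\otimes A$ are positive for all $t$, so the canonical class $H+h^*A$ is ample on every fiber. The general member is a divisor of bidegree $(4,6)$ in the product of $\P^2$ and an elliptic curve, and the special member has degree of irrationality $8$.
\end{example}

\end{document}
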